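\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Vinogradov's mean value theorem and decoupling for Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15 (Primary) 42B25, 11P05, 28A80 (Secondary)}

\begin{document}

\begin{abstract}
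We determine, up to a factor $X^\epsilon$, the number of solutions of Vinogradov's system in integers with restricted digits, for every base, digit set, degree and number of variables. We also express the sharp $\ell^2L^p$ decoupling exponent of the moment curve over an arbitrary set through the one-dimensional exponent of that set. As an application, Waring's problem with restricted digits in base $b$ needs only $b^{O(k)}$ summands, which is optimal up to the implied constant. The main tool is a scale-dependent inequality of Brascamp--Lieb type for entropy.
\end{abstract}
\maketitle

\section{Introduction}

Let $b\ge2$ and let $\cD\subset\{0,\dots,b-1\}$ be non-empty. For $X=b^n$, write
\[
\mathcal E(X)=\Big\{\sum_{i<n}d_ib^i: d_i\in\cD\Big\},\qquad Y=|\mathcal E(X)|.
\]
For integers $s,k\ge1$, let $J_{s,k}(X)$ be the number of solutions of
\[
x_1^j+\dots+x_s^j=x_{s+1}^j+\dots+x_{2s}^j\qquad(1\le j\le k)
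\]
with all $x_i\in\mathcal E(X)$. We abbreviate $K=k(k+1)/2$. The purpose of this paper is to find the rate of growth of $J_{s,k}(X)$ for all values of the parameters.

Let us first describe what is known. When all digits are allowed, the bound $J_{s,k}(X)\lesssim X^\epsilon(X^s+X^{2s-K})$ is the main conjecture in Vinogradov's mean value theorem. It was proved by Wooley \cite{W16} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for all $k$; see also \cite{BD,W19}. Its weighted form gives $J_{s,k}(X)\lesssim X^\epsilon Y^s$ for every digit set, but only for $s\le K$.

For thin sets one expects diagonal behavior for larger $s$. Biggs \cite{B21,B23} reached $s=tK$ in prime bases, with a loss governed by the number of representations of an integer as a sum of $t$ digits. Chang, de Dios Pont, Greenfeld, Jamneshan, Li and Madrid \cite{C+} treated all bases when $k=2$. They bounded the $L^{3p}$ decoupling constant of the parabola over a Cantor set by the $L^p$ decoupling constant of the Cantor set. For a fixed digit set, both results exceed the diagonal bound by a power of $X$ once $s>K$. Ryou \cite{R} obtained nearly optimal restriction estimates for specially constructed Cantor sets on the parabola, and Demeter \cite{D} used incidence bounds to improve the decoupling exponent for Ahlfors regular subsets of the parabola. To our knowledge, the sharp exponents have been open even for the middle thirds Cantor set and $k=2$.

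\begin{theorem}\label{thm:mv}
For all $b,\cD,s,k$ and $\epsilon>0$,
\[
Y^s+X^{1-K}J_{s,1}(X)\lesssim J_{s,k}(X)\lesssim X^\epsilon\big(Y^s+X^{1-K}J_{s,1}(X)\big).
\]
\end{theorem}

The linear count is explicit. Indeed, $J_{s,1}(b^n)$ is the $(0,0)$ entry of the $n$-th power of the carry matrix, whose $(c,c')$ entry, for $|c|,|c'|\le s$, counts the $d\in\cD^{2s}$ with $c+d_1+\dots+d_s-d_{s+1}-\dots-d_{2s}=bc'$.

We turn to decoupling. Let $\gamma(t)=(t,\dots,t^k)$. For $I=[u,u+\delta)$, let $A_I$ be the affine map with $A_I\gamma(t)=\gamma(u+\delta t)$, and put $\mathcal U_I=A_I([-1,1]^k)$. For a non-empty set $C\subset[0,1)$, let $\Gamma_k(C,p)$ be the infimum of the $\Gamma$ such that
\begin{equation}\label{eq:dec}
\Big\|\sum_I f_I\Big\|_{L^p(\R^k)}\lesssim\delta^{-\Gamma}\Big(\sum_I\|f_I\|_{L^p(\R^k)}^2\Big)^{1/2},\qquad \operatorname{supp}\widehat{f_I}\subset\mathcal U_I,
\end{equation}
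uniformly in dyadic $\delta$ and dyadic intervals $I_0$. Here $I$ runs over the dyadic subintervals of $I_0$ of length $\delta|I_0|$ that meet $C$. The exponent $\Gamma_1(C,p)$ involves no curvature.

\begin{theorem}\label{thm:dec}
For every $C$, every $k\ge1$ and $2\le p<\infty$,
\[
\Gamma_k(C,p)=\max\Big(0,\ \Gamma_1(C,p)-\frac{K-1}{p}\Big).
\]
\end{theorem}

\begin{corollary}\label{cor:dim}
If $C$ has Assouad dimension at most $\alpha\in(0,1]$, in particular if $C$ is Ahlfors regular of dimension $\alpha$, then $\Gamma_k(C,p)=0$ for
\[
2\le p\le 2+\frac{k(k+1)-2}{\alpha}.
\]
\end{corollary}
\begin{proof}
The sum in \eqref{eq:dec} has $O(\delta^{-\alpha-\epsilon})$ terms. Interpolating between $L^2$ and $L^\infty$ gives $\Gamma_1(C,p)\le\alpha(1/2-1/p)$.
\end{proof}

For the parabola the range is $p\le2+4/\alpha$. It cannot be enlarged, see Section~\ref{sec:ex}.

Green \cite{G} proved that every large integer is a sum of at most $b^{160k^2}$ $k$-th powers of integers whose digits take two given coprime values. Theorem~\ref{thm:mv} leads to the right order of the exponent.

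\begin{theorem}\label{thm:waring}
There is an absolute constant $C_0$ with the following property. Let $b\ge3$, $k\ge2$, and let $0\le d_1<d_2<b$ be coprime. Every sufficiently large integer is a sum of at most $b^{C_0k}$ numbers $x^k$, where all base $b$ digits of $x$ lie in $\{d_1,d_2\}$.
\end{theorem}

For the digits $\{0,1\}$, the numbers $b^{nk}-1$ require at least $(b-1)^k$ summands.

We close with some remarks on the proof. Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ} found the decoupling exponents of all quadratic surfaces by using Brascamp--Lieb inequalities without the scaling condition \cite{BCCT,M}. In their work, transversality is used over a finite range of scales, its strength is decided by a worst subspace, and the extremal examples concentrate near that subspace. Our problem has a similar feature. The second term in Theorem~\ref{thm:mv} comes from concentration near the $x_1$-axis, so we need a transversality inequality that treats this axis differently from the other directions. Proposition~\ref{prop:BL} is such an inequality. Its exponent in the other directions is the proportion of scales at which the frequency set branches. We prove it directly, in the entropy language of \cite{CC}, and we do not use any earlier decoupling theorem.

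Several ideas are borrowed. Lemma~\ref{lem:plane} rests on the dichotomy between uniform and atomic scales in Hochman's inverse theorem \cite{H}. Translating sets of scales by multiplication goes back to Bourgain \cite{Bo}; see also Orponen \cite{O1,O2}. In Section~\ref{sec:ind} we prune wave packets by amplitude as in \cite{GMW}, and we use the gain from low multiplicity that underlies refined decoupling \cite{GIOW}. Our argument gives no explicit values for the implied constants.

\subsection*{Organization of the paper}
Section~\ref{sec:ex} contains examples. The entropy inequality is proved in Section~\ref{sec:trans}, and a decoupling inequality for trees in Section~\ref{sec:ind}. Theorems~\ref{thm:mv} and~\ref{thm:dec} are deduced in Section~\ref{sec:proofs}, and Theorem~\ref{thm:waring} in Section~\ref{sec:waring}.

\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\Z$. For a parallelepiped $T$, $\lambda T$ is its dilate about its center.

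In Sections~\ref{sec:trans} and~\ref{sec:ind}, the integers $B,k\ge2$ are fixed and constants may depend on them. A \emph{tree} of depth $n$ is a non-empty family of $B$-adic subintervals of $[0,1)$ of length $B^{-n}$, called leaves, together with their ancestors. A node of length $B^{-j}$ has \emph{level} $j$, and its children are labeled by a \emph{digit set} in $\{0,\dots,B-1\}$. The tree is \emph{separated} if no digit set contains two consecutive integers. We identify a leaf with its left endpoint $u$, and write $u|_j$ for its ancestor of level $j$.

For $y\in\R$, $[y]_a$ is the $B$-adic interval of length $B^a$ containing $y$. Entropy $\HH$ and mutual information $\II$ are taken in base $B$.

\section{Examples}\label{sec:ex}

\subsection{Example: All digits}
Here $Y=X$ and $J_{s,1}(X)\sim X^{2s-1}$, so Theorem~\ref{thm:mv} recovers \cite{W16,BDG}.

\subsection{Example: Decimal digits $0$ and $1$}
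Let $k=2$, $b=10$ and $\cD=\{0,1\}$. We have $J_{s,1}(10^n)\ge\binom{2s}{s}^n$, with equality for $s\le9$ because no carries occur. Since $\binom{18}{9}<100\cdot2^9$ and $\binom{20}{10}>100\cdot2^{10}$, the bound $J_{s,2}(X)\lesssim X^\epsilon Y^s$ holds exactly for $s\le9$. The results quoted above give it for $s\le3$.

\subsection{Example: Short intervals of digits}
Let $0<\alpha<1$, let $b$ be large, and let $\cD=\{0,\dots,D-1\}$ with $D=\lfloor b^\alpha\rfloor$. The associated Cantor set $C$ has Assouad dimension at most $\alpha$. The $t\in[0,1]$ with $\|b^it\|\le1/(10D)$ for all $i<n$ form a set of measure at least $(20D)^{-n}$. On it, $|\sum_{y\in\mathcal E(X)}e(ty)|\ge(D/2)^n$. By Bernstein's inequality in $x_2,\dots,x_k$,
\[
\int_{[0,1]^k}\Big|\sum_{y\in\mathcal E(X)}e(x\cdot\gamma(y))\Big|^pdx\gtrsim (20\cdot2^p)^{-n}X^{1-K}Y^{p-1}.
\]
If $p>2+2(K-1)/\alpha$ and $b$ is large enough, this exceeds $Y^{p/2}$ by a power of $X$. Hence $\Gamma_k(C,p)>0$, and the range in Corollary~\ref{cor:dim} is optimal.

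\section{Transversality and entropy}\label{sec:trans}

\subsection{A scale-dependent inequality}
We identify $x\in\R^k$ with the polynomial $P(t)=x\cdot\gamma'(t)$ of degree less than $k$. Given also a leaf $u$, put
\[
P_i=P^{(i-1)}(u),\qquad \cT_a=([P_1]_a,[P_2]_{2a},\dots,[P_k]_{ka}).
\]
Thus $\cT_a$ records which wave packet in the direction $u|_a$ contains $x$.

\begin{definition}
Let $\eta,\tau>0$ and $0\le\rho\le1$. An \emph{$(\eta,\tau,\rho)$-configuration} of depth $n$ consists of a separated tree of depth $n$, a probability measure $\nu$ on its leaves, and a bounded random pair $(P,u)$, with the following properties for all $0\le a\le a'\le n$.
\begin{itemize}
\item[(C1)] The law of $u$ given $P$ is at most $B^{\eta n}\nu$.
\item[(C2)] Almost surely, at least $\rho(a'-a)-\eta n$ levels $j\in[a,a')$ are \emph{light}, meaning that $\nu(u|_{j+1})\le\frac12\nu(u|_j)$.
\item[(C3)] Given $u$, $[P_1]_{a'}$ and $[P_2]_{2a},\dots,[P_k]_{ka}$, the variable $[P_1]_a$ takes at most $B^{(1-\tau)(a'-a)+\eta n}$ values.
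\end{itemize}
\end{definition}

\begin{proposition}\label{prop:BL}
For all $c,\eps\in(0,1)$ there is $\eta>0$ such that the following holds for all large $n$. Every $(\eta,\tau,\rho)$-configuration of depth $n$ with $\tau\ge c$ satisfies, for some integer $a\in[n/(4k),n]$,
\[
\HH(\cT_0\mid\cT_a,u)\le\big(1-\tau+(K-1)(1-\rho)+\eps\big)a.
\]
\end{proposition}

The proposition relies on the following planar statement.

\begin{lemma}\label{lem:plane}
For all $c,\eps\in(0,1)$ there is $\eta_1>0$ such that the following holds for all large $\ell$. Let $U$ and $W$ be bounded integer-valued functions of a random variable $P$, with $0\le W<B^\ell$. Let $\theta_0,\dots,\theta_{\ell-1}$ be real random variables with finitely many values, and put $Z_j=\lfloor\theta_jW\rfloor$. Assume that
\begin{itemize}
\item[(a)] each interval of length $B^{\lfloor\eps\ell\rfloor}$ contains at most $B^{(1-c)\eps\ell}$ possible values of $U$;
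\item[(b)] the average over $j$ of $\II(U;W)+\II(U,W;\theta_j)+\II(U+Z_j;W\mid\theta_j)$ is at most $\eta_1\ell$.
\end{itemize}
Let $\cB$ be the random set of those $j$ with $\PP(B^{-j-1}\le|\theta_j|\le B^{-j}\mid P)\ge1/4$. Then
\[
\HH(W)\le\ell-\E|\cB|+O(\eps\ell).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:BL} assuming Lemma~\ref{lem:plane}]
It suffices to obtain $O(\eps)$ in place of $\eps$. Let $\eta_1$ be given by the lemma for $c/2$ and $\eps$. Choose a large integer $M$ in terms of $\eps$ and $\eta_1$, and then a small $\eta$. Put $\ell=\lfloor n/(2kM)\rfloor$ and $a=M\ell$.

\smallskip
\emph{Step 1: Copies of $u$.} A \emph{copy at level $j$} is a leaf $u'$ which, given $(P,u|_j)$, is independent of $u$ and has the same law. By (C1), $\II(P;u)\le\eta n$. Hence also
\[
\II(P;u'\mid u)\le\HH(u'\mid u|_j)-\HH(u'\mid P,u|_j)\le\eta n.
\]
Additional conditioning on a copy therefore changes any conditional entropy of functions of $(P,u)$, given $u$, by at most $\eta n$. The same holds for each further conditionally independent copy.

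Let $\cB^*$ be the set of levels $j$ at which a copy satisfies $u'|_{j+1}\ne u|_{j+1}$ with probability at least $1/4$, given $(P,u)$. Suppose that a light level $j$ is not in $\cB^*$. Then the law of $u|_{j+1}$ given $(P,u|_j)$ is at total variation distance at least $1/4$ from the corresponding conditional law under $\nu$. By (C1), the chain rule for relative entropy and Pinsker's inequality, the expected number of such levels is $O(\eta n)$. So, for $0\le a_1\le a_2\le n$,
\begin{equation}\label{eq:branch}
\E|\cB^*\cap[a_1,a_2)|\ge\rho(a_2-a_1)-O(\eta n).
\end{equation}

Now let $\rho\ge\eps$, $r\le a$ and $\sigma=\lfloor\eps\ell\rfloor$. Given $P$, the node $u|_{r+\sigma}$ has probability at most $B^{\eta n}2^{\eta n-\rho\sigma}\nu(u|_r)$, by (C1) and (C2). Outside an event of probability $B^{-\eta n}$, the node $u|_r$ has conditional probability at least $B^{-\eta n}\nu(u|_r)$. Since the tree is separated, a copy $u'$ at level $r$ satisfies
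\begin{equation}\label{eq:sep}
\PP\big(|u-u'|<B^{-r-\eps\ell}\big)\le\eps.
\end{equation}

\smallskip
\emph{Step 2: Choice of a root.} For $r\ge0$, write $u|_r=[v,v+B^{-r})$. \emph{Rescaling at level $r$} replaces $u$ by $B^r(u-v)$ and $P(t)$ by $B^{-r}P(v+B^{-r}t)$. This replaces $P_i$ by $B^{-ir}P_i$. We keep $v$ in all conditionings. In the rescaled variables, put
\[
\cQ_\beta=([P_i]_\beta)_{i\ge1},\qquad \mathcal Y_\beta=([P_i]_\beta)_{i\ge2},\qquad
\iota(r,\beta)=\II([P_1]_{\beta-\ell};\mathcal Y_\beta\mid\cQ_{\beta+\ell},u).
\]
Here $r\in[0,\eps a]$ and $\beta\in[0,ka)$ are multiples of $\ell$. In the original variables, the function
\[
F(y,r)=\HH\big([P_1]_y\ \big|\ [P_1]_{y+2\ell},\ ([P_i]_{y+(i-1)r})_{i\ge2},\ u\big)
\]
is non-decreasing in $r$ and takes values in $[0,2\ell]$. With $y=\beta+r-\ell$, we have
\[
\iota(r,\beta)\le F(y,r+2\ell)-F(y,r).
\]
For each of the $O(M)$ values of $y$, the sum over $r$ telescopes. Hence some $r$ satisfies $\sum_\beta\iota(r,\beta)\lesssim\ell/\eps$. Fix this $r$ and rescale. Call $\beta$ \emph{good} if $\beta\ge3\ell$ and $\iota(r,\beta)\le\eps\eta_1\ell$. Since $M$ is large, all but $\eps M$ values of $\beta$ are good.

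In the original variables, $\HH(\cT_0\mid\cT_a,u)\le Kr+\HH(\cT_r\mid\cT_{r+a},u)$. It therefore suffices to prove the proposition for the rescaled variables.

\smallskip
\emph{Step 3: One coordinate.} We claim that, for good $\beta$,
\begin{equation}\label{eq:one}
\HH([P'(u)]_\beta\mid\cQ_{\beta+\ell},u)\le(1-\rho+O(\eps))\ell.
\end{equation}
Condition on $u$ and $\cQ_{\beta+\ell}$. Let $U=\lfloor B^{\ell-\beta}P_1\rfloor$, and let $W$ be the residue of $\lfloor B^{-\beta}P_2\rfloor$ modulo $B^\ell$. Let $u_j$ be a copy at level $\ell+j$, and put $\theta_j=B^\ell(u_j-u)$. Hypothesis (a), with $c/2$, follows from (C3) at level $\beta-\ell$, because $\beta+\ell\le2(\beta-\ell)$.

In Taylor's formula for $P(u_j)$, the terms of order at least two are known up to $O(B^{-2\ell}B^{\beta+\ell})$. So, given $u$, $u_j$ and $\cQ_{\beta+\ell}$, the variables $U+Z_j$ and $[P(u_j)]_{\beta-\ell}$ determine each other up to $O(1)$ choices. Moreover, each of $\cQ_{\beta+\ell}$ and $\mathcal Y_\beta$ determines, and is determined by, its analogue at $u_j$ up to $O(1)$ choices. Since $(P,u_j)$ has the law of $(P,u)$, Step 1 gives
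\[
\II(U+Z_j;W\mid u,u_j,\cQ_{\beta+\ell})\le\iota(r,\beta)+\eta n+O(1).
\]
The other two terms in (b) have means at most $\iota(r,\beta)$ and $\eta n$. Thus (b) holds outside a set of values of $(u,\cQ_{\beta+\ell})$ of probability $O(\eps)$. By separation of the tree, $j\in\cB$ whenever the rescaled level $\ell+j$ lies in $\cB^*$. The lemma and \eqref{eq:branch} now give \eqref{eq:one}.

\smallskip
\emph{Step 4: Transversality.} Let $\mathcal P_\beta=([P_i]_{\min(\beta,ia)})_{i\ge1}$, so that $\mathcal P_0=\cT_0$ and $\mathcal P_{ka}=\cT_a$. Let $d=d(\beta)$ be the number of $i\in[2,k]$ with $ia>\beta$. We show that, for good $\beta$,
\begin{equation}\label{eq:many}
\HH(\mathcal Y_\beta\mid\mathcal P_{\beta+\ell},u)\le d(1-\rho)\ell+O(\eps\ell).
\end{equation}
This is trivial if $\rho<\eps$. Otherwise, take conditionally independent copies $v_1,\dots,v_d$ at the root, and condition on them at a cost $O(\eta n)$. By \eqref{eq:sep}, the points $u,v_1,\dots,v_d$ are $B^{-\eps\ell}$-separated outside an event of probability $O(\eps)$. That event contributes $O(\eps\ell)$.

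The polynomial $P'$ has degree at most $k-2$. The variable $\mathcal P_{\beta+\ell}$ gives its first $k-1-d$ Taylor coefficients at $u$ to accuracy $B^\beta$. By Hermite interpolation, these and the intervals $[P'(v_l)]_\beta$ determine $\mathcal Y_\beta$ up to $B^{O(\eps\ell)}$ choices. Also, $\mathcal P_{\beta+\ell}$ determines the analogue of $\cQ_{\beta+\ell}$ at $v_l$ up to $O(1)$ choices. So \eqref{eq:one} applies to each $[P'(v_l)]_\beta$, and \eqref{eq:many} follows by subadditivity.

For $\beta<a$, the coordinate $[P_1]_\beta$ contributes a further $(1-\tau)\ell+\eta n$ to $\HH(\mathcal P_\beta\mid\mathcal P_{\beta+\ell},u)$, by (C3). For $\beta\ge a$ it contributes nothing. We sum over $\beta$, using the trivial bound $k\ell$ in place of \eqref{eq:many} when $\beta$ is not good. Since $\sum_\beta d(\beta)\ell=(K-1)a$, this finishes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:plane}}
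Choose $\eps_1$ small in terms of $B,c,\eps$. Then choose $m$ large, then $m'$ much larger, and put $M=3m'$. We write $o(1)$ for quantities that tend to zero as $\eta_1\to0$ and $\ell\to\infty$. Let $\mathcal I$ be the set of multiples of $m'$ in $[2m',\eps\ell]$.

We will use the following fact three times. Let $Z$ be integer-valued and let $F$ be another random variable. Compare the law of $Z$ given $F$ with the unconditional law, both restricted to $[Z]_i$, normalized, and viewed at resolution $B^{i-M}$. If $\Delta_i$ is their total variation distance, then the chain rule and Pinsker's inequality give
\begin{equation}\label{eq:pinsker}
\sum_{i\ge1}\E\Delta_i^2\lesssim M\,\II(Z;F).
\end{equation}
The chain rule is applied for each value of $F$ separately, so the grid may be translated by an integer depending on $F$.

\smallskip
\emph{Step 1: Large Fourier coefficients.} Fix a smooth $0\le\psi\le1$ supported in $[\eps_1,1-\eps_1]$ and equal to $1$ on $[2\eps_1,1-2\eps_1]$. Let $\psi_Q$ be its rescaling to an interval $Q$. Add a suitable integer to $U$, found by averaging. We may then assume that, on average over $i\in\mathcal I$, the probability that $U$ is within $3\eps_1B^i$ of an endpoint of $[U]_i$ is $O(\eps_1)$.

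Call a $B$-adic interval $Q$ of length $B^i$ \emph{resonant} if there is $\xi$ with $B^m\le\xi B^i\le B^{m'}$ such that
\[
\Phi_Q:=\E\big(\psi_Q(U)e(\xi U)\mid U\in Q\big)\quad\text{satisfies}\quad|\Phi_Q|\ge(\xi B^i)^{-2/3}.
\]
Fix one such $\xi=\xi(Q)$, and let $t=t(Q)$ be the integer with $B^{-3}<\xi B^t\le B^{-2}$.

Call a $B$-adic subinterval of $Q$ of length $B^{i-m'}$ \emph{heavy} if its conditional probability is at least $B^{-(1-c/2)m'}$. Suppose that $Q$ is not resonant, and weight the conditional law by $\psi_Q$. By Parseval's identity with the Fej\'er kernel, the sum of the squared masses of these subintervals is
\[
\lesssim B^{-m'}\Big(B^m+\sum_{l\ge1}l^{-4/3}\Big)\lesssim B^{m-m'}.
\]
So the heavy subintervals on which $\psi_Q=1$ have total conditional probability $O(B^{m-cm'/2})\le\eps_1$.

By (a), with probability $1-o(1)$ the value of $U$ has probability at least $B^{-(1-3c/4)\eps\ell}$ given $[U]_{\lfloor\eps\ell\rfloor}$. In that case $[U]_{i-m'}$ is heavy for a proportion at least $c/5$ of the $i\in\mathcal I$. By Markov's inequality, with probability at least $1-\eps$,
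\begin{equation}\label{eq:res}
[U]_i\text{ is resonant for a proportion at least $c/10$ of the }i\in\mathcal I.
\end{equation}

\smallskip
\emph{Step 2: A large coefficient determines $W$ locally.} Call a $B$-adic interval \emph{atomic} if the law of $W$, conditioned on it, gives mass at least $1-\eps_1$ to some interval of relative length $\eps_1$. We claim that, on average over $i\in\mathcal I$ and $0\le j<\ell$,
\begin{equation}\label{eq:atomic}
\PP\big(Q=[U]_i\text{ is resonant},\ B^{-j-1}\le|\theta_j|\le B^{-j},\ [W]_{t(Q)+j}\text{ is not atomic}\big)=o(1).
\end{equation}
Write $\theta=\theta_j$ and $Z=Z_j$, and let $\mu_\theta$ be the law of $U+Z$ given $\theta$. We apply \eqref{eq:pinsker} to the following three pairs of laws:
\begin{enumerate}
\item the law of $U$ on $Q$, given $(W,\theta)$ and unconditionally;
\item the law of $U+Z$ on $Q+Z$, given $(W,\theta)$ and given only $\theta$;
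\item the law of $W$ on $[W]_{t+j}$, given $(U,\theta)$ and unconditionally.
\end{enumerate}
Each of the three mutual informations is bounded by the expression in (b). Also, $i-t$ takes boundedly many values. So outside an event $\mathcal N$ of average probability $o(1)$, all three distances are at most $B^{-M}$.

Assume the first two conditions in \eqref{eq:atomic}. Put
\[
\Psi(z)=\int\psi_Q(y-z)e(\xi y)\,d\mu_\theta(y).
\]
Given $(W,\theta)$, the law of $U+Z$ is the translate by $Z$ of the law of $U$. Outside $\mathcal N$, comparisons (1) and (2) therefore give
\[
e(\xi Z)\Phi_Q=\frac{\Psi(Z)}{\mu_\theta(Q+Z)}+O_{\eps_1}(B^{m'-M}).
\]
Let $z_0$ be $\theta$ times the left endpoint of $[W]_{t+j}$, so that $|Z-z_0|\le2B^t$. The function $\psi_Q(\cdot-z_0)$ is still supported in $Q+Z$. Hence replacing $\Psi(Z)$ by $\Psi(z_0)$ changes the right side by $O_{\eps_1}(B^{t-i})$. Since $B^{t-i}\le(\xi B^i)^{-1}$, both errors are $O_{\eps_1}(B^{-m/3})|\Phi_Q|$.

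The denominator $\mu_\theta(Q+Z)$ is positive. Comparing arguments, we see that $\xi\theta W$ is determined modulo one by $(U,\theta,[W]_{t+j})$, up to $O_{\eps_1}(B^{-m/3})$. As $W$ runs through $[W]_{t+j}$, the number $\xi\theta W$ moves linearly through an interval of length between $B^{-4}$ and $1/4$. So outside $\mathcal N$, the variable $W$ lies in a subinterval of relative length $\eps_1/2$ that depends only on $(U,\theta,[W]_{t+j})$.

By Markov's inequality, the probability of $\mathcal N$ given these data is at most $\eps_1/2$, except with average probability $o(1)$. Comparison (3) then shows that $[W]_{t+j}$ is atomic. This proves \eqref{eq:atomic}.

\smallskip
\emph{Step 3: Counting levels.} At the cost of a factor $4$, we may replace the condition on $\theta_j$ in \eqref{eq:atomic} by $j\in\cB$. Combine this with \eqref{eq:res}. With probability at least $1-2\eps$, there is a resonant $Q=[U]_i$ such that $[W]_{t(Q)+j}$ is atomic for all but $\eps\ell$ of the $j\in\cB$. These levels are distinct, and $0\le t(Q)\le\eps\ell$. So the expected number of $l\in[1,\ell]$ with $[W]_l$ atomic is at least $\E|\cB|-O(\eps\ell)$.

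Let $m_0=\lfloor\log_B(1/\eps_1)\rfloor\ge1/\eps$. By the chain rule,
\[
m_0\HH(W)=\sum_{l=1}^{\ell+m_0}\HH([W]_{l-m_0}\mid[W]_l).
\]
The entropy inside any interval $[W]_l$ is at most $m_0$. Inside an atomic one it is at most $2+\eps_1m_0=O(\eps m_0)$. The lemma follows.\qed

\section{Induction on scales}\label{sec:ind}

For a finite set $\cD\subset\Z$, let $\Lambda_{q,p}(\cD)$ be the best constant in
\[
\Big\|\sum_{d\in\cD}g_d\Big\|_{L^p(\R)}\le\Lambda\Big(\sum_{d\in\cD}\|g_d\|_{L^p(\R)}^q\Big)^{1/q},\qquad\operatorname{supp}\widehat{g_d}\subset[d-1,d+1].
\]
The upper bounds in Theorems~\ref{thm:mv} and~\ref{thm:dec} both come from the next result.

\begin{theorem}\label{thm:tree}
Let $2\le q<p<\infty$. Consider a separated tree of depth $n$, and numbers $c_j$ such that the digit set $\cD$ of every node of level $j$ satisfies
\begin{equation}\label{eq:adm}
c_j\ge\max\big(2,\ |\cD|^{1/2-1/q},\ 2B^{(1-K)/p}\Lambda_{q,p}(\cD)\big).
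\end{equation}
If $\operatorname{supp}\widehat{f_I}\subset\mathcal U_I$ for each leaf $I$, then for every $\epsilon>0$,
\[
\Big\|\sum_If_I\Big\|_p\lesssim_{B,k,p,q,\epsilon}B^{\epsilon n}c_0\cdots c_{n-1}\Big(\sum_I\|f_I\|_p^q\Big)^{1/q}.
\]
\end{theorem}

We may assume that $c_j\le2B$. The proof turns a near-extremizer into a configuration that contradicts Proposition~\ref{prop:BL}.

\subsection{A formulation that allows cutoffs}
For $I=[u,u+\delta)$, let
\[
T_I=\{x:|x\cdot\gamma^{(i)}(u)|\le\delta^{-i},\ 1\le i\le k\}.
\]
Let $D_{I,1},\dots,D_{I,k}$ be the first order differential operators whose symbols are the coordinates of $A_I^{-1}\xi$. In particular, $D_{I,1}=\delta^{-1}(\frac1{2\pi i}\partial_1-u)$. Put
\[
|f|_{I,N}=\sum_{|\alpha|\le N}|D_I^\alpha f|,\qquad \|f\|_{I,N}=\big\||f|_{I,N}\big\|_p.
\]
If $I'\subset I$, then $T_I\subset O(1)T_{I'}$ and $|D_I^\alpha f|_{I',N}\lesssim|f|_{I',N+|\alpha|}$. Multiplication by a cutoff that is smooth at the scale of $T_I$ increases $|f|_{I,N}$ by at most a constant factor. If $\operatorname{supp}\widehat f\subset\mathcal U_I$, then $\|f\|_{I,N}\lesssim\|f\|_p$.

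Let $\Gamma$ be the infimum of the $\Gamma'\ge0$ for which there is an $N$ such that
\begin{equation}\label{eq:sob}
\Big\|\sum_If_I\Big\|_p\lesssim B^{\Gamma'n}c_0\cdots c_{n-1}\Big(\sum_I\|f_I\|_{I,N}^q\Big)^{1/q}
\end{equation}
for all trees as in the theorem and all smooth $f_I$. Then $\Gamma\le1$, and it suffices to prove that $\Gamma=0$. Suppose that $\Gamma>0$. By affine rescaling, \eqref{eq:sob} also applies between any node and its descendants at a later level.

Fix a small $\eta>0$, then a large integer $G$, and then a small $\epsilon>0$. Fix $N\ge k+2$ for which \eqref{eq:sob} holds with $\Gamma'=\Gamma+\epsilon$. We use trees of depth $GL$, where $L$ is arbitrarily large, and put $R=B^L$. The nodes of level $aL$ form \emph{generation} $a$. Put
\[
C_a=\prod_{aL\le j<(a+1)L}c_j,\qquad N_a=2Na.
\]
We write $\lessapprox$ for an inequality up to a factor $R^{O(\epsilon)}$, valid for large $L$. The constant in the exponent may depend on $G$ but not on $\epsilon$.

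By the definition of $\Gamma$, for arbitrarily large $L$ there are a tree of depth $GL$ and functions $\tilde f_I$ on its leaves with
\begin{equation}\label{eq:ext}
\sum_I\|\tilde f_I\|_{I,N_G+N}^q=1,\qquad\Big\|\sum_I\tilde f_I\Big\|_p\gtrapprox R^{G\Gamma}C_0\cdots C_{G-1}.
\end{equation}
Divisibility of the depth by $G$ is arranged by splitting into $O(B^G)$ subtrees. By a partition of unity and Minkowski's inequality, we may assume that all $\tilde f_I$ are supported in one cube of side $R^{kG}$.

\subsection{Pruning wave packets}
For each node $I$, tile $\R^k$ by translates $T$ of $T_I$, called packets. Let $\chi_T$ be an adapted partition of unity, with $\chi_T$ supported in $2T$. For $a=G,G-1,\dots,0$, we will select some nodes $I$ of generation $a$ and some of their packets, and put
\[
f_I=\sum_{T\text{ selected}}\chi_T\tilde f_I.
\]
We make sure that the sum of these $f_I$ still satisfies the lower bound in \eqref{eq:ext}. The following steps are carried out in order. For $a=G$ only the third is needed.

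\smallskip
\emph{Branching.} Let $S_I$ be the set of selected descendants of $I$ in generation $a+1$. For $I'\in S_I$, count the levels between $I$ and $I'$ that are light for the uniform measure on $S_I$. By pigeonholing, we keep only the nodes $I$ with $M_a\le|S_I|<2M_a$, and only the set $S_I'$ of those $I'\in S_I$ with exactly $\rho_aL$ light levels. Here $M_a$ and $\rho_a$ do not depend on $I$. Put $\tilde f_I=\sum_{I'\in S_I'}f_{I'}$.

\smallskip
\emph{Multiplicity.} Call $I'\in S_I'$ \emph{active} for a packet $T$ of $I$ if a selected packet of $I'$ meets $R^{k+1}T$. Discard $T$ if fewer than $R^{-\sqrt\epsilon}M_a$ nodes are active for it. We justify this below.

\smallskip
\emph{Amplitude.} Define
\[
\lambda_T=\Big(\frac1{|T|}\int_{3T}|\tilde f_I|_{I,N_a+N}^2\Big)^{1/2}.
\]
Select the remaining packets with $\lambda_T\sim\lambda_a$, and the nodes for which these packets have total volume $\sim V_a$. The numbers $\lambda_a$ and $V_a$ are found by pigeonholing. There are only $L^{O(1)}$ classes, because there are $R^{O(G)}$ relevant packets, all amplitudes are at most $R^{O(G)}$, and amplitudes below a suitable power of $R$ are negligible.

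\smallskip
Put $E_a=\lambda_aV_a^{1/p}$. For a selected node $I$, Sobolev's and H\"older's inequalities give
\begin{equation}\label{eq:amp}
|f_I|_{I,N_a}\lesssim\lambda_a,\qquad\|f_I\|_{I,N_a}\lesssim E_a\lesssim\|\tilde f_I\|_{I,N_a+N}.
\end{equation}
Applying \eqref{eq:sob} to the derivatives of $\tilde f_I$, we obtain
\begin{equation}\label{eq:step}
E_a\lessapprox R^\Gamma C_aM_a^{1/q}E_{a+1}.
\end{equation}

Let us justify the second step. Localize $\tilde f_I$ to translates of $R^kT_I$. The cutoffs are smooth at the scale of every $T_{I'}$. On a translate that meets the double of a discarded packet, fewer than $R^{-\sqrt\epsilon}M_a$ of the $f_{I'}$ are non-zero. Apply \eqref{eq:sob} and H\"older's inequality on each such translate, and sum the $p$-th powers. This gives
\[
\Big\|\sum_{T\text{ discarded}}\chi_T\tilde f_I\Big\|_{I,N}\lessapprox R^{-\sqrt\epsilon(1/q-1/p)}R^\Gamma C_aM_a^{1/q}E_{a+1}.
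\]
Now use \eqref{eq:sob} above generation $a$ and \eqref{eq:step} below it. Each node under consideration has at least $M_a\cdots M_{G-1}$ selected leaves, and there are $O(E_G^{-q})$ selected leaves in all. So the discarded packets contribute
\[
\lessapprox R^{-\sqrt\epsilon(1/q-1/p)}R^{G\Gamma}C_0\cdots C_{G-1}.
\]
As $q<p$ and $\epsilon$ is small, this is negligible compared with \eqref{eq:ext}.

At the end of the construction, $E_0\gtrapprox R^{G\Gamma}\prod_aC_a$, while $E_G\prod_aM_a^{1/q}\lesssim1$. Hence every inequality \eqref{eq:step} can be reversed. Define $\kappa_a$ by
\[
\lambda_a=R^{\kappa_a}C_aM_a^{1/q}\lambda_{a+1}.
\]
Then
\begin{equation}\label{eq:growth}
V_{a+1}=R^{p(\kappa_a-\Gamma)+O(\epsilon)}V_a.
\end{equation}

\subsection{Using one-dimensional estimates}

\begin{lemma}\label{lem:sparse}
Let $I$ be a selected node of generation $a$, and let $a<a'\le G$. Every translate $\Sigma$ of $T_I+[-R^{a'},R^{a'}]e_1$ meets $O(R^{a'-a-\omega})$ selected packets of $I$, where
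\[
\omega=\max\Big(\sum_{a\le i<a'}2\kappa_i,\ \sum_{a\le i<a'}\big(p\kappa_i-(K-1)\rho_i\big)\Big).
\]
\end{lemma}
\begin{proof}
For $I'=[u',u'+\delta')\in S_I'$, let $g_{I'}$ be a function on $\R$ with spectrum in $[u'-\delta',u'+\delta']$. We claim that
\begin{align}
\Big\|\sum_{I'}g_{I'}\Big\|_2&\lesssim C_a\Big(\sum_{I'}\|g_{I'}\|_2^q\Big)^{1/q},\label{eq:L2}\\
\Big\|\sum_{I'}g_{I'}\Big\|_p&\le C_aR^{(K-1)\rho_a/p}\Big(\sum_{I'}\|g_{I'}\|_p^q\Big)^{1/q}.\label{eq:Lp}
\end{align}
The first bound follows from orthogonality and \eqref{eq:adm}. For the second, split $S_I'$ into at most $2^L$ classes according to the set of light levels. Within a class, a node at a level $j$ that is not light has only one child, which costs $1\le c_j/2$. A light level costs $\Lambda_{q,p}\le B^{(K-1)/p}c_j/2$. Multiplying these factors and summing over the classes gives \eqref{eq:Lp}.

Up to a constant, both bounds hold without the spectral assumption if the norms on the right include $D_{I',1}^2g_{I'}$. To see this, decompose $g_{I'}$ smoothly into pieces with spectrum in $u'+\delta'[l-1,l+1]$, $l\in\Z$. These pieces gain a factor $(1+|l|)^{-2}$, and for fixed $l$ they have a common modulation.

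We apply these estimates to the derivatives of $\tilde f_I$ on lines parallel to $e_1$, cut off at length $R^{a'}$. Since $|f_{I'}|_{I',N'}\lesssim|\tilde f_{I'}|_{I',N'}$ for every fixed $N'$, we can iterate down to generation $a'$. There we use the pointwise bound in \eqref{eq:amp}, which is allowed because $N_a+N+2(a'-a)\le N_{a'}$. So the averages of $|\tilde f_I|_{I,N_a+N}^2$ and $|\tilde f_I|_{I,N_a+N}^p$ over a constant dilate of $\Sigma$ are
\[
\lesssim\lambda_a^2R^{-\sum2\kappa_i}\quad\text{and}\quad\lesssim\lambda_a^pR^{-\sum(p\kappa_i-(K-1)\rho_i)},
\]
respectively. Since $|\Sigma|\sim R^{a'-a}|T_I|$, the lemma follows from the definition of $\lambda_T$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}
The numbers $\kappa_a$ are bounded independently of $G$. The upper bound follows from Lemma~\ref{lem:sparse}. For the lower bound, each selected packet of $I$ lies in a constant dilate of a selected packet of some $I'\in S_I$. So $V_a\lesssim RV_{a+1}$, and we use \eqref{eq:growth}.

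If $G$ is large in terms of $\eta$, there are an interval $[a_0,a_0+Q]$ of generations with $Q\ge1/\eta$, and numbers $\kappa$ and $\rho\in[0,1]$, such that
\begin{equation}\label{eq:lin}
\sum_{a\le i<a'}(\kappa_i,\rho_i)=(a'-a)(\kappa,\rho)+O(\eta Q)\qquad(a_0\le a\le a'\le a_0+Q).
\end{equation}
Indeed, let $Q_0=\lceil1/\eta\rceil$ and let $G$ be a large power of $Q_0$. The mean square of the averages of $(\kappa_i,\rho_i)$ over the $Q_0$-adic blocks of a given length is bounded and monotone in that length. So one of its increments is very small. Then some block has average within $\eta$ of the averages over all of its $Q_0$ sub-blocks, which gives \eqref{eq:lin}.

Fix a selected node $I_0$ of generation $a_0$, and let $x$ be uniformly distributed on the union of its selected packets. Starting from the packet $T$ that contains $x$, choose uniformly a node that is active for $T$, and take one of its selected packets meeting $R^{k+1}T$. Repeat this down to generation $a_0+Q$, and call the last node $u$. For large $R$, every packet $T'$ met on the way satisfies
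\begin{equation}\label{eq:near}
x\in R^{k+2}T'.
\end{equation}
Let $\nu$ be the law obtained by choosing instead uniformly from $S_I$ at each step.

Rescale $I_0$ to $[0,1)$, let $P$ be the polynomial attached to $x$, and put $n=QL$. At each step, the conditional probability of a node is at most $2R^{\sqrt\epsilon}$ times its probability under $\nu$. This gives (C1). Note that $L\le\eta n$, so rounding levels to generations and dilating packets by $R^{O(1)}$ cost only $B^{O(\eta n)}$. Thus \eqref{eq:lin} gives (C2), and together with \eqref{eq:near} and Lemma~\ref{lem:sparse} it gives (C3). These hold with $O(\eta)$ in place of $\eta$, and with
\[
\tau=\max\big(2\kappa,\ p\kappa-(K-1)\rho\big).
\]

Let $V$ be the volume of the rescaled set on which $x$ is uniform. Then
\[
\HH(\cT_0\mid u)\ge\log_BV-\II(P;u)-O(1)\ge\log_BV-O(\eta n).
\]
For any level $a\le n$ and any $u$, by \eqref{eq:growth}, \eqref{eq:lin} and \eqref{eq:near}, the variable $\cT_a$ takes at most $VB^{(p\kappa-p\Gamma-K)a+O(\eta n)}$ values. Therefore
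\begin{equation}\label{eq:lower}
\HH(\cT_0\mid\cT_a,u)\ge(K-p\kappa+p\Gamma)a-O(\eta n).
\end{equation}
The left side is at most $Ka$. Taking $a=n$, we get $\kappa\ge\Gamma-O(\eta)$, so $\tau\ge\Gamma$ for small $\eta$.

If $\eta$ is small enough, Proposition~\ref{prop:BL} applies with $c=\eps=\Gamma/2$. For some $a\ge n/(4k)$, it bounds the left side of \eqref{eq:lower} by
\[
\big(K-\tau-(K-1)\rho+\Gamma/2\big)a\le(K-p\kappa+\Gamma/2)a.
\]
This contradicts \eqref{eq:lower} for small $\eta$. Hence $\Gamma=0$.\qed

\section{Proofs of Theorems~\ref{thm:mv} and~\ref{thm:dec}}\label{sec:proofs}

The cases $k=1$, $s=1$ and $p=2$ are trivial, and we exclude them.

\subsection{Lower bounds}
The diagonal solutions give $J_{s,k}(X)\ge Y^s$. For a fixed value of $x_1+\dots+x_s$, the remaining power sums take $O(X^{K-1})$ values. So $J_{s,1}(X)\lesssim X^{K-1}J_{s,k}(X)$ by the Cauchy--Schwarz inequality.

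For Theorem~\ref{thm:dec}, a single interval shows that $\Gamma_k\ge0$. Rescale $I_0$ to $[0,1)$. For $I=[u,u+\delta)$, let $g_I(t)=e(ut)h_I(\delta t)$ with $\operatorname{supp}\widehat{h_I}\subset[-1,1]$. Fix a Schwartz function $\phi$ with $\phi(0)=1$ and $\operatorname{supp}\widehat\phi\subset[-1,1]$. Put
\[
f_I(x)=e(x\cdot\gamma(u))\,h_I(\delta x\cdot\gamma'(u))\prod_{i=2}^k\phi\big(\delta^ix\cdot\gamma^{(i)}(u)/i!\big).
\]
Then $\operatorname{supp}\widehat{f_I}\subset\mathcal U_I$ and $\|f_I\|_p\sim\delta^{(1-K)/p}\|g_I\|_p$. On the $x_1$-axis, $f_I$ restricts to $g_I$. Bernstein's inequality gives $\|\sum g_I\|_p\lesssim\|\sum f_I\|_p$. Hence $\Gamma_1\le\Gamma_k+(K-1)/p$.

\subsection{Upper bound in Theorem~\ref{thm:dec}}
Let $B$ be a large power of two. After rescaling and splitting into $O(B)$ pieces, we may assume that $I_0=[0,1)$ and $\delta=B^{-n}$. Sorting the intervals $I$ by the parities of their base $B$ digits gives at most $2^n$ separated trees. Every digit set satisfies $\Lambda_{2,p}\le A_\epsilon B^{\Gamma_1+\epsilon}$, where $A_\epsilon\ge1$ does not depend on $B$. So Theorem~\ref{thm:tree} applies with $q=2$ and
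\[
c_j=2A_\epsilon B^{\max(0,\Gamma_1-(K-1)/p)+\epsilon}.
\]
It gives $\Gamma_k\le\max(0,\Gamma_1-(K-1)/p)+\epsilon+\log_B(4A_\epsilon)$. Let $B\to\infty$ and then $\epsilon\to0$.

\subsection{Upper bound in Theorem~\ref{thm:mv}}
Let $p=2s$ and $2\le q<p$, and let $B$ be a large power of $b$. By translation invariance and the triangle inequality, we may assume that $X=B^n$. For $d\in\mathcal E(B)$, let $w(d)$ count the tuples in $\mathcal E(B)^{2s}$ with
\[
d_1=d,\qquad|d_1+\dots+d_s-d_{s+1}-\dots-d_{2s}|\le2s.
\]
Then $1\le w(d)\le B^{2s}$ and $\sum_dw(d)\le(4s+1)J_{s,1}(B)$. Let $\operatorname{supp}\widehat{g_d}\subset[d-1,d+1]$. Expanding the $p$-th power and using the inequality of arithmetic and geometric means gives
\[
\Big\|\sum_dg_d\Big\|_p^p\le\sum_dw(d)\|g_d\|_p^p.
\]

Partition $\mathcal E(B)$ into $O(\log B)$ classes by the parity of $d$ and the dyadic size of $w(d)$. Each class $\cD'$ satisfies $\Lambda_{q,p}(\cD')^p\lesssim J_{s,1}(B)/|\cD'|$. Choosing a class $\cD_j$ at each level splits $X^{-1}\mathcal E(X)$ into $O(\log B)^n$ separated trees. For each of them, \eqref{eq:adm} holds with numbers $c_j$ such that
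\[
\big(c_j|\cD_j|^{1/q}\big)^p\lesssim_s B^{p/q-1}\max\big(|\mathcal E(B)|^s,\ B^{1-K}J_{s,1}(B)\big).
\]
Apply Theorem~\ref{thm:tree} to $f_I(x)=e(x\cdot\gamma(u))\varphi(x/\lambda)$, where $\varphi\neq0$ is a Schwartz function with compact spectrum, and let $\lambda\to\infty$. By periodicity and the triangle inequality,
\[
J_{s,k}(X)\lesssim_{B,q,\epsilon}X^{\epsilon+p/q-1}\,O(\log B)^{pn}\max\big(Y^s,\ X^{1-K}J_{s,1}(B)^n\big).
\]
Solving the linear equation digit by digit shows that $J_{s,1}(B)^n\le J_{s,1}(X)$. It remains to take $q$ close to $p$ and $B$ large.\qed

\section{Waring's problem: proof of Theorem~\ref{thm:waring}}\label{sec:waring}

Let $\cD=\{d_1,d_2\}$ and $\Delta=d_2-d_1$. Let $x$ be uniform on $\mathcal E(X)$, $X=b^n$, and put $f_n(\alpha)=\E\,e(\alpha x^k)$. As in \cite{G}, the main step is a Weyl estimate without logarithmic loss. We derive it from Theorem~\ref{thm:mv} by Vinogradov's classical method. Constants in exponents are absolute in this section.

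\subsection{A Weyl estimate}

\begin{lemma}\label{lem:weyl}
There are $A\le(bk)^{O(1)}$ and $Q_0=Q_0(b,k)$ with the following property. If $Q\ge Q_0$ and $|f_n(\alpha)|\ge1/Q$, then $\|q\alpha\|\le Q^AX^{-k}$ for some integer $1\le q\le Q^A$.
\end{lemma}
\begin{proof}
Let $s=10(bk)^3$. For the digits $\{0,1\}$,
\[
2^{-2sm}J_{s,1}(b^m)=\int_0^1\prod_{i<m}\cos^{2s}(\pi b^it)\,dt\le\Big(\max_t\frac1b\sum_{i<b}\cos^{2s}\frac{\pi(t+i)}b\Big)^m\le\Big(\frac{1+be^{-s/b^2}}b\Big)^m.
\]
Since $2^s\ge b^K$, Theorem~\ref{thm:mv} gives
\begin{equation}\label{eq:big}
b^{Km}J_{s,k}(b^m)\lesssim2^{2sm+m/100}.
\end{equation}

Let $m$ be the least multiple of $10$ exceeding $40s\log_2Q$. If $n<10m$, we can take $q=1$. Otherwise, let $i$ be an integer in $[3km,k(n-3m)]$. Write $i=(k-1)l+l'$ with $l=\lceil(i+m)/k\rceil$. Then $0\le l'\le l-m$ and $l+m\le n$. Fix the digits outside two blocks, so that
\[
x=x_0+\Delta b^{l'}y+\Delta b^lz,
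\]
where $y$ and $z$ have $m/10$ and $m$ digits from $\{0,1\}$. For some $x_0$ we have $\E_y|\E_z\,e(\alpha x^k)|^{2s}\ge Q^{-2s}\ge2^{-m/20}$.

Put $\alpha'=k\Delta^k\alpha$. The coefficient of $z^{k-1}$ in $\alpha x^k$ is $\alpha'b^iy$ plus a constant. Suppose that these coefficients are $b^{-m}$-separated modulo one. The $k$-dimensional large sieve, applied to the $s$-th power of the sum over $z$, then gives
\[
\sum_y\Big|\sum_ze(\alpha x^k)\Big|^{2s}\lesssim b^{Km}J_{s,k}(b^m).
\]
By \eqref{eq:big}, this means $2^{m/20}\lesssim2^{m/100}$, which is false for large $Q$.

So $\alpha'b^i$ is within $b^{-m}$ of a rational $r_i$ with denominator at most $b^{m/10}$. Since $|r_{i+1}-br_i|\le(b+1)b^{-m}<b^{-m/5}$, we have $r_{i+1}=br_i$ throughout the range of $i$. Hence $|\alpha'b^{3km}-r_{3km}|\le b^{6km}X^{-k}$. The lemma follows with $A=O(ks\log b)$.
\end{proof}

\subsection{Local conditions}
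Let $\mu_n$ be the law of $(x^k/X^k,x^k)$ on $\R\times\widehat\Z$, where $\widehat\Z=\prod_p\Z_p$. Let $\mu$ be any weak subsequential limit of $\mu_n$. Given any fixed number of leading and final digits of $x$, the middle digits equidistribute $x$ on a coset of the multiples of $\Delta$ modulo any integer coprime to $b$. So the support of $\mu$ consists of the $k$-th powers of the elements of a product set. Its factors are the real Cantor set, the Cantor set in $\Z_b=\prod_{p\mid b}\Z_p$, and a coset of $\Delta\Z_p$ for each $p\nmid b$.

Fix an integer $t\le(bk)^{O(1)}$ with $t\ge\max(2A+1,2b,4k)$, and put $q=kb^2\Delta^{k+3}$. We claim that the support of $\mu^{*t}$ contains a set
\begin{equation}\label{eq:box}
\mathcal O=(\text{an open interval of length }b^{-2k-1})\times(\text{a coset of }q\widehat\Z).
\end{equation}
It suffices to check this in each factor.

In $\R$, take $2b$ numbers whose first $k+1$ digits are $d_2$ and whose other digits are $d_1$. On this cylinder, the derivative of $x^k$ varies by a factor at most $2$. So switching a digit in position $j>k+1$ to $d_2$ raises the sum of $k$-th powers by an amount in $[\lambda b^{-j},2\lambda b^{-j}]$, for a fixed $\lambda\ge b^{-k}$. A remainder in $[0,2\lambda b^{1-j}]$ can therefore be reduced to one in $[0,2\lambda b^{-j}]$. Iterating gives the interval.

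In $\Z_b$, take $b$ numbers with last digit $d_1$ and $b$ with last digit $d_2$, all other digits being $d_1$. By the binomial theorem, switching the digit of $b^j$, $j\ge2$, in a number with last digit $d_i$ adds $k\Delta b^jd_i^{k-1}$ modulo $k\Delta b^{j+1}\Z_b$. Since $d_1$ and $d_2$ are coprime, successive switches reach every element of a coset of $k\Delta b^2\Z_b$.

Let $p\nmid b$. If $p\nmid\Delta$, we use the classical fact that every element of $\Z_p$ is a sum of $4k$ $k$-th powers; see \cite[Chapter 2]{V}. If $p\mid\Delta$, the coset contains an element $y$ that divides $\Delta$ in $\Z_p$. The $k$-th powers of $y(1+p^2\Delta\Z_p)$ form the set $y^k(1+kp^2\Delta\Z_p)$, which contains a coset of $q\Z_p$. This proves the claim.

\subsection{The circle method}
By Lemma~\ref{lem:weyl}, the set of $\alpha\in[0,1]$ with $|f_n(\alpha)|\ge1/Q$ has measure $O(Q^{2A}X^{-k})$. Summing dyadically gives
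\[
X^k\int_{|f_n|<1/Q}|f_n|^t\lesssim1/Q.
\]
For fixed $Q$, the remaining $\alpha$ have the form $r+\beta X^{-k}$ with $(\beta,r)$ in a compact subset of $\R\times\mathbb Q/\Z$. There $f_n(\alpha)=\widehat{\mu_n}(\beta,r)$, which converges uniformly to $\widehat\mu(\beta,r)$ along the subsequence. It follows that $\widehat\mu\in L^t$, so $\mu^{*t}$ has a continuous density $F$. It also follows that, for independent copies $x_i$ of $x$ and uniformly in $N$,
\[
X^k\,\PP(x_1^k+\dots+x_{2t}^k=N)=(F*F)(N/X^k,N)+o(1).
\]
The set where $F>0$ is open and dense in the set $\mathcal O$ of \eqref{eq:box}. Hence $F*F>0$ on $\mathcal O+\mathcal O$.

This holds for every subsequential limit. So, with $\sigma=b^{-2k-1}$, for every large $n$ the sums of $2t$ $k$-th powers from $\mathcal E(X)$ contain a progression with difference $q$, first term $v\le2tX^k$ and diameter at least $\sigma X^k$.

If $q\mid h$, the $h$-fold sumset of this progression contains all multiples of $q$ in $[hv,hv+h\sigma X^k]$. The intervals for $h$ and $h+q$ overlap once $h\ge h_0:=2tq/\sigma$. Letting $h$ range from $h_0$ to $h_1:=2tb^kh_0/\sigma$, we cover all multiples of $q$ in
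\[
[2th_0X^k,\ 2th_0(bX)^k].
\]
As $n$ varies, these intervals cover a half-line. Finally, every residue modulo $q$ is a sum of at most $2q$ terms $d_1^k$ and $d_2^k$. The total number of summands is at most $2th_1+2q\le b^{O(k)}$.\qed

\end{document}
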